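\documentclass[a4paper,12pt]{article}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\G}{\mathbf{G}}

\title{Profinite isomorphism problem for linear hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that no algorithm decides whether two residually finite hyperbolic groups have the same finite quotients. The problem is unsolvable already for pairs $H<G$ of quasiconvex subgroups of one cocompact arithmetic lattice in $SU(n,1)$, where $G=H*_BA$ is an amalgamated free product with $A$ and $B$ fixed. We also show that the profinite completion of every finitely presented group is a retract of the profinite completion of a quasiconvex subgroup of this lattice.
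\end{abstract}

\section{Introduction}

The finite quotients of a finitely generated residually finite group $G$ need not determine it, as Baumslag \cite{Bau} showed for virtually cyclic groups. The ambiguity is recorded by the genus of $G$ in the sense of Grunewald and Zalesskii \cite{GZ}. It consists of the finitely generated residually finite groups, up to isomorphism, whose profinite completion is isomorphic to $\widehat G$.

De Bessa, Porto and Zalesskii \cite{BPZ} found formulas for the genus within families of free products with finite amalgamation (see \cite{BPZ2} for HNN-extensions). They analyse two isomorphism problems, one for the groups and one for their completions, and compare the answers. The second problem is present in any calculation of a genus.

\begin{question}
For which classes of finitely presented residually finite groups can one decide whether two groups of the class have isomorphic profinite completions?
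\end{question}

Bridson and Wilton \cite{BW14} proved that this cannot be done for all finitely presented residually finite groups. Their examples, like the Grothendieck pairs of Bridson and Grunewald \cite{BG}, are direct products and fibre products, so they are far from hyperbolic. Hyperbolic groups have solvable isomorphism problem \cite{Sel,DG}. In classes whose members are distinguished by their completions, such as Fuchsian groups \cite{BCR}, the profinite problem is then solvable as well. This leads to the following question.

\begin{question}\label{q2}
Can one decide whether two residually finite hyperbolic groups belong to the same genus?
\end{question}

Residual finiteness is the point of the question. A hyperbolic group that is not residually finite was recently constructed in \cite{OAI}, and by \cite{BW15} it follows that triviality of $\widehat G$ is undecidable for hyperbolic $G$. But non-trivial groups with trivial completion say nothing about the genus.

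We answer Question \ref{q2} in the negative, even for linear groups.

\begin{thm}\label{main}
There are a torsion-free cocompact arithmetic lattice $\Gamma<SU(n,1)$, for some $n$, and a recursive sequence of pairs $H_j<G_j$ of quasiconvex subgroups of $\Gamma$, such that the set $\{j\mid \widehat H_j\cong\widehat G_j\}$ is not recursively enumerable.
\end{thm}

These groups are torsion-free, hyperbolic and linear over $\Z$. Each is given by a finite presentation together with matrices for its generators. We deduce the theorem from a more precise statement about amalgamated free products.

\begin{thm}\label{general}
There are a lattice $\Gamma$ as above, quasiconvex subgroups $B<A$ of $\Gamma$, and an algorithm with the following property. Given a finite presentation of a group $Q$ and a word $w$ in its generators, it produces quasiconvex subgroups $H<G$ of $\Gamma$ such that:
\begin{itemize}
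\item[(i)] $G=H*_BA$, and $H$ has infinite index in $G$;
\item[(ii)] the induced homomorphism $\widehat H\to\widehat G$ is surjective;
\item[(iii)] this homomorphism is injective if and only if $w=1$ in $\widehat Q$;
\item[(iv)] $\widehat Q$ is a retract of $\widehat H$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
\begin{itemize}
\item[(i)] Consider pairs of linear hyperbolic groups with different sets of finite quotients. The least order of a finite group that is a quotient of exactly one of them is not bounded by a recursive function of the lengths of their presentations.
\item[(ii)] Every finite group is a retract of the profinite completion of a torsion-free linear hyperbolic group.
\end{itemize}
\end{cor}

The proof starts with a $2$-complex that encodes $(Q,w)$. We replace each cell by a totally geodesic subvariety of a compact ball quotient. The fundamental group of the resulting configuration contains $Q$. We then apply an automorphism of $\C$. This keeps all finite coverings, but by Shimura's reciprocity law it moves the vertices of every cell far apart. The conjugate configuration therefore has a quasiconvex fundamental group, and $Q$ survives in its completion.

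The principle that conjugation preserves finite coverings and may change the topology is due to Serre \cite{Ser}. It was applied to Shimura varieties by Milne and Suh \cite{MS} and to ball quotients by Stover \cite{Sto}. No originality is claimed for the idea of using it to obtain non-separable quasiconvex subgroups (Proposition \ref{curve}), which is only an ingredient here. Replacing cells by arithmetic manifolds recalls strict hyperbolization \cite{CD}, and our proof of quasiconvexity is a combination argument in the tradition of \cite{Git,BC}.

Section 2 collects background. Section 3 describes the effect of conjugation on totally geodesic subvarieties. The pair $B<A$ is constructed in Section 4 and the configuration in Section 5. Quasiconvexity is proved in Section 6, and the results above in Section 7.

We use \cite{RZ} for profinite groups, \cite{BH} for hyperbolic groups and \cite{PR} for arithmetic groups. Varieties may be reducible. A statement holds for \emph{sufficiently divisible} $k$ if it holds for all multiples of some positive integer.

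\section{Preliminary Results}

Our source of undecidability is the following theorem.

\begin{thm}[Slobodskoi \cite{Slo}, see {\cite[Section 2]{BW15}}]\label{slob}
There is a finitely presented group $Q$ such that the set of words in its generators that are trivial in $\widehat Q$ is not recursive.
\end{thm}

\subsection{Diagrams of varieties}

A \emph{diagram} $Z$ over a finite connected poset consists of connected compact polyhedra $Z_a$ and maps $Z_a\to Z_b$ for $a\le b$, compatible with composition. We write $\pi_1(Z)$ for the fundamental group of its homotopy colimit. A covering of the homotopy colimit is the same as a system of coverings $Z'_a\to Z_a$ with compatible maps $Z'_a\to Z'_b$ that identify $Z'_a$ with the pull-back of $Z'_b$.

For a complex variety, or a diagram of varieties and morphisms, the superscript $\sigma$ denotes base change by $\sigma\in Aut(\C)$.

\begin{lem}\label{conj}
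Let $Z^-\to Z^+$ be a morphism of diagrams of complex projective varieties, and let $Y^\pm=(Z^\pm)^\sigma$. There are isomorphisms $\widehat{\pi_1(Z^\pm)}\cong\widehat{\pi_1(Y^\pm)}$ that commute with the homomorphisms induced by $Z^-\to Z^+$ and $Y^-\to Y^+$.
\end{lem}

\begin{proof}
By the Riemann existence theorem \cite[XII.5.1]{SGA}, finite coverings of the homotopy colimit are compatible systems of finite \'etale coverings. Base change by $\sigma$ is an equivalence between the categories of such systems. It commutes with pull-back and with taking fibres over corresponding base points.
\end{proof}

\subsection{Ball quotients}

Let $E=\Q(e^{2\pi i/5})$. Its ring of integers $\Oo$ is a principal ideal domain, and $\varepsilon=(1+\sqrt5)/2$ is a unit. For $n\ge2$ give $V_n=E^{n+1}$, with basis $e_0,\dots,e_n$, the unimodular Hermitian form
$$h(x,y)=-\varepsilon x_0\bar y_0+x_1\bar y_1+\dots+x_n\bar y_n .$$
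It is definite at the other infinite place, hence anisotropic over $E$. Let $\B^n$ be the complex hyperbolic space of negative lines in $\C^{n+1}$, with curvature in $[-4,-1]$. We use the same letter for a negative vector and its point of $\B^n$, and put $o=e_0$.

The level $k$ is always a multiple of $3$. Let $\Gamma_n(k)$ be the group of isometries of $(\Oo^{n+1},h)$ congruent to $1$ modulo $k$, and let $\Gamma_n=\Gamma_n(3)$. By Minkowski's lemma these groups are torsion-free. Determinants of their elements are roots of unity congruent to $1$ modulo $3$, hence equal to $1$. So they are cocompact lattices in $SU(n,1)$, and $X_n(k)=\Gamma_n(k)\backslash\B^n$ is a smooth projective variety. A subgroup of $\Gamma_n$ is quasiconvex if and only if its orbits in $\B^n$ are.

By a \emph{subspace} we mean an $E$-subspace $U\subseteq V_n$ containing a negative vector. It defines a totally geodesic ball $\B(U)\subseteq\B^n$. Its stabilizer $\Delta_U$ in $\Gamma_n$ acts cocompactly on $\B(U)$. It acts on the totally definite space $U^\perp$ through a finite group, hence trivially, again by Minkowski's lemma.

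Let $Z(U)\subseteq X_n(k)$ be the image of $\B(U)$, a closed irreducible subvariety. Its \emph{lifts} are the $\Gamma_n(k)$-translates of $\B(U)$. We call it \emph{embedded} if distinct lifts are disjoint.

A \emph{coordinate embedding} $V_m\to V_n$ fixes $e_0,e_1,e_2$ and sends the basis injectively into the basis. It induces an embedding $X_m(k)\to X_n(k)$. Indeed, let $\iota$ be the diagonal involution with fixed space $V_m$. If $\gamma\in\Gamma_n(k)$ and $\gamma\B^m$ meets $\B^m$, then $\gamma\iota\gamma^{-1}\iota\in\Gamma_n(k)$ fixes a point. So it is trivial, and $\gamma$ preserves $V_m$.

\begin{lem}\label{geom}
\begin{itemize}
\item[(i)] Let $U,U'$ be subspaces with $\B(U)\cap\B(U')\ne\emptyset$. There is $\kappa$ such that every geodesic segment from $\B(U)$ to $\B(U')$ passes within $\kappa$ of their intersection.
\item[(ii)] For every $a>0$ there are $R\ge\lambda\ge1$, independent of $n$, with the following property. Write $\ell$ for the length of a subpath of a given path in $\B^n$, and $d$ for the distance between its ends. If $\ell\le d+a$ for all subpaths with $\ell\le R$, then $\ell\le\lambda d+\lambda$ for all subpaths.
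\end{itemize}
\end{lem}

\begin{proof}
(i) Form a triangle with third vertex in the intersection. By thinness, the segment has a point within a universal distance of both balls. The set of such points lies within a bounded distance of an orbit of $\Delta_U$ and of an orbit of $\Delta_{U'}$. By discreteness it lies within a bounded distance of an orbit of $\Delta_U\cap\Delta_{U'}$, and this group preserves the intersection.

(ii) This is the local-to-global principle for quasigeodesics \cite[Chapitre 3]{CDP}.
\end{proof}

\section{Conjugates of totally geodesic subvarieties}

Let $\widehat\Oo=\prod_{\mathfrak p}\Oo_{\mathfrak p}$. The prime $11$ splits completely in $E$. Let $\xi\in\widehat\Oo^{\times}$ be $-1$ at one prime above $11$ and $1$ at all other primes, and put $u=\xi/\bar\xi$. Then
$$u\bar u=u^2=1,\qquad u\equiv1\pmod 3,\qquad u\notin E .$$
For a negative vector $x\in V_n$ define a unitary involution over the finite adeles by
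$$r_x(v)=v+(u-1)\frac{h(v,x)}{h(x,x)}\,x .$$
It fixes $x^\perp$ and has determinant $u$.

Call $x$ \emph{good} if $x\in\Oo^{n+1}$ and $h(x,x)$ is a negative unit. Then $r_x$ has entries in $\widehat\Oo$ and is congruent to $1$ modulo $3$. By strong approximation for $SU(h)$, the set
$$\Phi_x=\{c\in\Gamma_n\mid c\equiv r_or_x \pmod k\}$$
is non-empty, so it is a coset of $\Gamma_n(k)$.

\begin{prop}\label{recip}
There are $\sigma\in Aut(\C)$ and isomorphisms $X_n(k)^\sigma\cong X_n(k)$, for all $n$ and $k$, that are compatible with change of level and with coordinate embeddings, and have the following property. If a subspace $U$ contains a good vector $x$, then $Z(U)^\sigma$ is identified with $Z(cU)$ for $c\in\Phi_x$.
\end{prop}

\begin{proof}
Let $\G$ be the unitary group of $h$, viewed over $\Q$, so that $\G(\mathbb R)=U(n,1)\times U(n+1)$. To $z\in\B^n$ attach the homomorphism $\C^*\to U(n,1)\times 1$ under which $a$ acts by $a/\bar a$ on $z$ and trivially on $z^\perp$. This is a Shimura datum of abelian type with reflex field $E$ (cf.\ \cite[\S27]{GGP}). Let $\mathcal K(k)$ be the group of isometries of $\widehat\Oo^{n+1}$ congruent to $1$ modulo $k$. The variety
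$$Sh=\G(\Q)\backslash\B^n\times\G(\Af)/\mathcal K(k)$$
contains $X_n(k)$ as the component of points $[z,1]$.

We use the existence of canonical models (\cite{Del}, \cite[\S\S12--14]{Mil}) in the following form. The varieties $Sh$ have models over $E$, and change of level and coordinate embeddings are defined over $E$. If $z\in V_n$ is negative, its homomorphism factors through the unitary group of the line $Ez$. The reciprocity map of this torus sends an idele $\xi$ to $(\xi/\bar\xi)^{\pm1}$, the sign depending on conventions. Choose $\sigma\in Aut(\C/E)$ acting on $E^{ab}$ as the Artin symbol of our $\xi$. Since $u=u^{-1}$, the reciprocity law reads
\begin{equation}\label{law}
\sigma[z,g]=[z,r_zg]\qquad(z\in V_n\text{ negative},\ g\in\G(\Af)).
\end{equation}

Let $Z(U,g)$ be the irreducible subvariety $\{[z,g]\mid z\in\B(U)\}$ of $Sh$. Regard $SU(U)$ as a $\Q$-subgroup of $\G$ acting trivially on $U^\perp$. By strong approximation, any $f\in SU(U)(\Af)$ is the product of a rational element of $SU(U)$ and an element of $g\mathcal K(k)g^{-1}$. Hence $Z(U,fg)=Z(U,g)$.

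For negative $z\in U$ we have $r_zr_x\in SU(U)(\Af)$. So (\ref{law}) gives $\sigma[z,1]\in Z(U,r_z)=Z(U,r_x)$. These points $[z,1]$ are dense in $Z(U,1)$. Comparing dimensions, we get $\sigma Z(U,1)=Z(U,r_x)$.

The element $r_o$ normalizes $\mathcal K(k)$, so right multiplication by $r_o$ is an automorphism of $Sh$. Its composite with $\sigma$ takes $Z(U,1)$ to
$$Z(U,r_xr_o)=Z(cU,cr_xr_o)=Z(cU,1).$$
For $U=V_n$ this shows that the composite preserves $X_n(k)$. It gives the required isomorphisms.
\end{proof}

We fix $\sigma$ and these identifications, and write $Y(U)=Z(U)^\sigma\subseteq X_n(k)$. If $x\in U$ is good, the lifts of $Y(U)$ are the balls $c\B(U)$ with $c\in\Phi_x$.

\begin{lem}\label{sep}
Let $R\ge0$, and let $U_1,U_2$ be subspaces of $V_n$ satisfying one of the following conditions:
\begin{itemize}
\item[(a)] $U_1\subseteq U_2$, and $U_1$ contains a good vector $x$;
\item[(b)] $U_i=\langle x,y_i\rangle$, where $x$ is good and $x,y_1,y_2$ are part of a basis of $\Oo^{n+1}$;
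\item[(c)] $U_1\cap U_2=0$, and each $U_i$ contains a good vector $x_i$.
\end{itemize}
For sufficiently divisible $k$ the following holds for $(U_1,U_2)$, and simultaneously for all its $\Gamma_n$-translates. In cases (a) and (b), every pair of lifts of $Y(U_1)$ and $Y(U_2)$ at distance at most $R$ has the form $(c\B(U_1),c\B(U_2))$ with $c\in\Phi_x$. In case (c) there is no such pair.
\end{lem}

\begin{proof}
Put $x_1=x_2=x$ in cases (a) and (b), and let $r=r_{x_1}r_{x_2}$ and $\Delta_i=\Delta_{U_i}$. By cocompactness, the elements $\gamma\in\Gamma_n$ with $d(\B(U_1),\gamma\B(U_2))\le R$ form finitely many double cosets $\Delta_1\gamma\Delta_2$. Their closures in $GL_{n+1}(\widehat\Oo)$ are the compact sets $\overline\Delta_1\gamma\overline\Delta_2$. Take $k$ so divisible that each of these sets either contains $r$ or has no element congruent to $r$ modulo $k$. This condition is unchanged by translation by $\Gamma_n$.

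Let $c_i\B(U_i)$, with $c_i\in\Phi_{x_i}$, be at distance at most $R$. Then $\gamma=c_1^{-1}c_2$ is congruent to $r$. Hence
$$\gamma=\lambda_1r\lambda_2,\qquad\lambda_i\in\overline\Delta_i .$$
Here $\lambda_i$ has determinant $1$ and fixes $U_i^\perp$ pointwise.

In case (c), the map $\lambda_1r_{x_1}$ is the identity on $U_1^\perp$ and agrees with $\gamma$ on $U_2^\perp$. These two spaces span $V_n$, so its matrix has entries in $E$. Its determinant is $u\notin E$, a contradiction.

In the other cases $r=1$ and $\gamma\in\Gamma_n(k)$. In case (a), $\gamma$ fixes $U_2^\perp$, so it preserves $U_2$, and we take $c=c_1$.

In case (b), use the $h$-dual of a basis containing $x,y_1,y_2$. It provides a basis $f_1,\dots,f_n$ of $x^\perp\cap\Oo^{n+1}$ each of whose members lies in $U_1^\perp$ or in $U_2^\perp$. Thus $\lambda_1f_j$ equals $f_j$ or $\gamma f_j$, so it lies in $f_j+k\Oo^{n+1}$. Since $h(x,x)$ is a unit, $x,f_1,\dots,f_n$ is a basis of $\Oo^{n+1}$. Hence there is a unit $\eta$ with $h(v,x)=\eta\det(v,f_1,\dots,f_n)$ for all $v$. As $\lambda_1$ is an isometry of determinant $1$,
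$$h(v,\lambda_1x)=\eta\det(v,\lambda_1f_1,\dots,\lambda_1f_n).$$
By unimodularity $\lambda_1x\in x+k\Oo^{n+1}$. Therefore $\lambda_1\in\Gamma_n(k)$, and so $\lambda_2\in\Gamma_n(k)$. Each $\lambda_i$ preserves $U_i$, and we take $c=c_1\lambda_1$.
\end{proof}

The case $U_1=U_2$ shows that $Y(U_1)$ is embedded for sufficiently divisible $k$. So is $Z(U_1)$, because $\Gamma_n$ normalizes $\Gamma_n(k)$.

\section{The amalgamated subgroup}

Put $W=V_2$ and $\Lambda=\Gamma_2$.

\begin{lem}\label{gens}
There are non-trivial $g_0,\dots,g_m\in\Lambda$ such that $g_1,\dots,g_m$ generate $\Lambda$ and the $2m+2$ planes $\langle o,g_i^{\pm1}o\rangle$ are distinct.
\end{lem}

\begin{proof}
Take a finite list of non-trivial generators in which one is repeated. We replace each entry $\gamma$ in turn by a pair $g,\ g^{-1}\gamma$. We need the four vectors
$$go,\quad\gamma^{-1}go,\quad g^{-1}o,\quad g^{-1}\gamma o$$
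to span with $o$ four planes distinct from one another and from the earlier ones. These are finitely many Zariski open conditions on $g$ in the real algebraic group $SU(2,1)$. By Borel's density theorem it suffices to satisfy each of them separately.

Each vector can be moved off a given plane. The last two give distinct planes when $go\notin\langle o,\gamma o\rangle$. If the first two never did, then $\det(o,z,\gamma^{-1}z)$ would vanish for all $z$. Replacing $z$ by $z+o$, we would find that $\gamma$ fixes the point $o$, which is false. Finally, multiplying $g$ on the right by elements of $SU(o^\perp)$ fixes the first two vectors and rotates the last two through all directions at $o$. This deals with the remaining pairs.

Let $g_0$ be one of the elements coming from the repeated entry.
\end{proof}

Put $L_i=\langle o,g_io\rangle$, so that the planes of the lemma are the $L_i$ and the $g_i^{-1}L_i$. For a sufficiently divisible level $q$, the curve $C_i=Z(L_i)\subset X_2(q)$ is embedded, with fundamental group $\Sigma_i=\Delta_{L_i}\cap\Gamma_2(q)$. Mark on it the images of $o$ and $g_io$, which are distinct.

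Let $D$ be the projective curve obtained from the disjoint union of the $C_i$ by gluing all $2m+2$ marked points to one point, with independent branches. The projections $C_i\to X_2(3)$ define a morphism $D\to X_2(3)$. We have
$$\Pi:=\pi_1(D)=\mathop{*}_{i=0}^m\big(\Sigma_i*\langle\tau_i\rangle\big),$$
where the loop $\tau_i$ is the image of the segment $[o,g_io]$. The induced homomorphism $\pi:\Pi\to\Lambda$ is the inclusion on each $\Sigma_i$ and sends $\tau_i$ to $g_i$. In particular it is surjective.

\begin{prop}\label{curve}
For sufficiently divisible $q$, the conjugate morphism $D^\sigma\to X_2(3)$ induces an embedding of $\pi_1(D^\sigma)$ as a quasiconvex subgroup of $\Lambda$.
\end{prop}

\begin{proof}
The discs $\B(L_i)$ and $\B(g_i^{-1}L_i)$ meet at $o$ at angles bounded below by some $\theta>0$. Choose $a$ such that two segments meeting at an angle at least $\theta$ have total length at most $a$ more than the distance between their free ends. Let $R\ge\lambda$ be given by Lemma \ref{geom}(ii).

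The curve $D^\sigma$ is glued from the curves $Y(L_i)$ at the points $Y(\langle o\rangle)$ and $Y(\langle g_io\rangle)$. By Lemma \ref{sep}(a),(c), for sufficiently divisible $q$ every non-constant geodesic arc in $Y(L_i)$ between marked points is longer than $R$. The pointed curve $(Y(L_i),Y(\langle g_io\rangle))$ lifts to $(c\B(L_i),cg_io)$ with $c\in\Lambda$, and similarly at the other marked point. So the branches of $D^\sigma$ at the base point of $X_2(3)$ are still those given by the $L_i$ and the $g_i^{-1}L_i$.

A non-trivial element of $\pi_1(D^\sigma)$ is represented by a concatenation of such arcs in which each arc leaves by a branch different from the one by which the previous arc arrived. Its lift to $\B^2$ is a broken geodesic with segments longer than $R$ and angles at least $\theta$. By Lemma \ref{geom}(ii) it is a uniform quasigeodesic with distinct ends. This proves injectivity. The lift stays within a bounded distance of an orbit of $\pi_1(D^\sigma)$, so the orbit is quasiconvex by stability of quasigeodesics.
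\end{proof}

Fix such a $q$. For a multiple $k$ of $q$, to be chosen in the next section, put
$$D_k=D\times_{X_2(3)}X_2(k),\qquad A=\Gamma_2(k),\qquad B=\pi_1(D_k^\sigma).$$
Since $\pi$ is onto, $D_k$ is connected, with fundamental group $\pi^{-1}(A)$. Its conjugate is a finite connected covering of $D^\sigma$. Thus $B$ embeds in $A$ as a quasiconvex subgroup. The index is infinite, since $B$ has cohomological dimension $2$ and $A$ has cohomological dimension $4$.

\section{Configuration associated with a presentation}

Let $Q$ be given by a finite presentation and let $w$ be a word in its generators. Define $\pi_w:\Pi\to\Lambda*Q$ to agree with $\pi$ on all the $\Sigma_i$ and on $\tau_1,\dots,\tau_m$, and to send $\tau_0$ to $g_0w$. In this section ``fixed'' means independent of $(Q,w)$.

\subsection{The complex}

\begin{lem}\label{degree}
One can construct algorithmically a finite connected simplicial $2$-complex $M$ with $\pi_1(M)=Q$, in which $w$ is represented by a cycle of three edges and the vertex degrees are bounded by an absolute constant.
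\end{lem}

\begin{proof}
After adding a generator and a relator we may assume that $w$ is a generator. Let $N$ be a path with one $3$-cycle attached at each vertex, one for each generator. Consider the cube complex $N\times[0,l]^2$, with integer subdivision and $l$ large.

Read the $j$-th relator as a closed edge path in $N$. Follow it at height $2j$ in the third coordinate, advancing one unit in the second coordinate after each edge, and return at height $2j+1$. This represents the relators by disjoint embedded loops.

Take the $2$-skeleton and add a diagonal to each square. Attach a disc along each loop, triangulated by an annular strip of triangles surrounding a polygon with a zigzag triangulation.
\end{proof}

Let $J$ be the finite generating set of $\Pi$ consisting of the $\tau_i$ and the $a\tau_i$, where $a$ runs over a fixed finite set of non-trivial generators of $\Sigma_i$. For such an element $y$ we have $\langle o,\pi(y)o\rangle=L_i$ and $\langle o,\pi(y)^{-1}o\rangle=g_i^{-1}L_i$. So the elements $1$ and $\pi(y)^{\pm1}$, $y\in J$, are all distinct.

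Let $\Theta_*$ be the rose with petals $J$. Map it to $D$ by sending the petal $y$ to the image of $[o,\pi(y)o]$ in $C_i$. This induces the obvious surjection $\pi_1(\Theta_*)\to\Pi$.

Form the \emph{collar} $\Theta_*\times[0,1]$, and identify $\Theta_*$ with its bottom. Divide the top of each rectangle into three edges, and join each of the two new vertices to the nearer bottom corner. The rectangle is now cut into two triangles and a quadrilateral whose base is the petal.

Attach to the top of the collar a fixed finite simplicial $2$-complex containing that top as a subcomplex. Choose it so that its fundamental group is $\Lambda*\langle b\rangle$, with $\langle b\rangle$ infinite cyclic, the petal $y$ represents $\pi_b(y)$, and $b$ is represented by a $3$-cycle disjoint from the collar. Finally glue $M$ along this cycle, identifying $b$ with $w$. The result is a complex $K_*$ with $\pi_1(K_*)=\Lambda*Q$ in which the petal $y$ represents $\pi_w(y)$.

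Let $\widetilde K$ be the covering of $K_*$ with group $\Lambda$ defined by killing $Q$, and let $K=A\backslash\widetilde K$. Let $\widetilde\Theta$ and $\Theta$ be the preimages of $\Theta_*$. Then $\widetilde\Theta$ is the Cayley graph of $\Lambda$ with respect to $\pi(J)$. We take $k$ so divisible that $\Theta$ has no loops or multiple edges.

Call a vertex \emph{inner} if it is not in $\Theta$ (or $\widetilde\Theta$), and write $s_\Theta$ for the intersection of a closed cell $s$ with this graph. The construction gives the following properties, in both $K$ and $\widetilde K$.
\begin{itemize}
\item[(K1)] Cells are embedded, and two cells meet in a common face or not at all.
\item[(K2)] Each $s_\Theta$ is empty, a vertex or an edge. It is not an edge if $s$ is a triangle.
\item[(K3)] If $s$ and $s'$ share an inner vertex, then $s_\Theta$ and $s'_\Theta$ lie in one cell of the graph.
\end{itemize}

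\subsection{The subspaces}

Choose a $\Lambda$-equivariant map $x\mapsto p_x$ from the vertices of $\widetilde K$ to the set of vectors $\Lambda o$. We require that $p_g=go$ for the vertices $g\in\Lambda$ of $\widetilde\Theta$, that $p$ be constant on each lift of $M$, and that the choice over the fixed part of $K_*$ be fixed.

Colour the inner vertices of $K$ by integers $j(x)\in\{3,\dots,n\}$, where $n\geq 5$. Two distinct inner vertices must get different colours if they lie in cells with a common vertex, or if both lie over the collar. The degrees are bounded, so a greedy algorithm does this with $n$ depending only on $k$. Lift the colouring to $\widetilde K$ and put
$$v_x=p_x\quad(x\in\widetilde\Theta),\qquad v_x=p_x+e_{j(x)}\quad(x\text{ inner}).$$
These vectors are good, since $h(v_x,v_x)$ is $-\varepsilon$ or $1-\varepsilon=-\varepsilon^{-1}$. For a cell $s$ of $\widetilde K$ let $U_s$ be the span of the $v_x$ with $x\in s$, and let $\B_s=\B(U_s)$. Put $U_\emptyset=0$.

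\begin{lem}\label{linear}
Let $s,s'$ be cells of $\widetilde K$.
\begin{itemize}
\item[(i)] $U_s\cap W=U_{s_\Theta}$.
\item[(ii)] If $s$ and $s'$ share an inner vertex, then $U_s\cap U_{s'}=U_{s\cap s'}$.
\item[(iii)] $U_s$ lies in a coordinate copy of $V_5$. If $t,t'$ are faces of $s$, then $U_t\cap U_{t'}=U_{t\cap t'}$, and $U_t,U_{t'}$ satisfy in that copy, in some order, one of the conditions of Lemma \ref{sep}.
\end{itemize}
\end{lem}

\begin{proof}
The vectors of the inner vertices of two cells with a common vertex are independent modulo $W$. The vectors of the two ends of an edge of $\widetilde\Theta$ are independent. With (K2) and (K3) this gives all the statements about intersections. A cell has at most three inner vertices, so $U_s$ lies in a copy of $V_5$.

Nested faces satisfy (a) and disjoint faces satisfy (c). It remains to consider two edges $xy_1$ and $xy_2$ of $s$. If at most one of these three vertices is in $\widetilde\Theta$, their vectors are part of a basis, because the elements of $\Lambda o$ are primitive. Otherwise, by (K2), we may assume that $x,y_1\in\widetilde\Theta$ and that $y_2$ is inner. Then replace $v_{y_1}$ by a vector completing $v_x$ to a basis of $\langle v_x,v_{y_1}\rangle\cap\Oo^3$. In both cases (b) holds.
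\end{proof}

We now choose the constants. Consider the pairs $(U_s,U_{s'})$ for cells with a common vertex, and the pairs $(U_t,U_{t'})$ for faces of one cell. Up to the action of $\Lambda$ and renumbering of colours, they belong to a finite list that does not depend on $Q$, $w$, $k$ or $n$. So we may make the following choices, in this order.

\begin{itemize}
\item[(1)] Choose $\kappa$ as in Lemma \ref{geom}(i) for the following pairs: $(U_s,U_{s'})$ with $s\cap s'\neq\emptyset$; $(U_s,W)$ with $s_\Theta\ne\emptyset$; and $(W\oplus F,W\oplus F')$, where $F$ and $F'$ are spanned by disjoint sets of at most two vectors $e_j$, $j\ge3$.
\item[(2)] Choose $R\ge\lambda$ as in Lemma \ref{geom}(ii) for $a=6\kappa+1$, and put $R_1=3R+4\kappa$.
\item[(3)] Choose $k$, subject to the earlier conditions, so that Lemma \ref{sep} holds in $X_5(k)$ with constant $R_1$ for all the pairs in Lemma \ref{linear}(iii).
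\item[(4)] Choose $n$ large enough for the colouring.
\end{itemize}
All these numbers are fixed.

\subsection{The diagrams}

Order the cells of $K$ by inclusion, and add a maximal element $\omega$ lying above exactly the cells of $\Theta$. For a cell $s$ of $K$ let $Z_s=Z(U_s)\subseteq X_n(k)$. This does not depend on the lift of $s$ to $\widetilde K$, and it is embedded by (3). Putting $Z_\omega=X_2(k)$, we obtain a diagram $Z^+$ of subvarieties of $X_n(k)$ and inclusions.

For $s\subseteq\Theta$ the inclusion $Z_s\to X_2(k)$ factors through $D_k$. Indeed, an edge $(g,g\pi(y))$ of $\widetilde\Theta$ spans $gL_i$ for the index $i$ of $y$. The map $z\mapsto g^{-1}z$ gives a morphism $Z_s\to C_i\to D$ over $X_2(3)$, and both ends of the edge go to the singular point of $D$. Replacing $Z_\omega$ by $D_k$, we obtain a diagram $Z^-$ and a morphism $Z^-\to Z^+$.

\begin{prop}\label{before}
The homomorphism $\pi_1(Z^-)\to\pi_1(Z^+)$ is surjective. It induces an isomorphism of profinite completions if and only if $w=1$ in $\widehat Q$. Moreover, $Q$ is a retract of $\pi_1(Z^-)$.
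\end{prop}

\begin{proof}
The map $\pi_1(D_k)\to A$ is onto with kernel $\ker\pi$. By van Kampen's theorem, $\pi_1(Z^+)$ is the quotient of $\pi_1(Z^-)$ by the normal closure of the image of $\ker\pi$.

Map each cell $s$ of $K$ to $Z_s$ as follows. Send the vertices to the points $v_x$ and the edges to geodesic segments, and extend over each $2$-cell inside the contractible ball $\B_s$. On $\Theta$ this gives the lift $\Theta\to D_k$ of $\Theta_*\to D$. We obtain a homomorphism $\alpha:\pi_1(K)\to\pi_1(Z^-)$. Here $\pi_1(K)$ is the preimage of $A$ in $\Lambda*Q$, so it has finite index and contains $Q$. Since $\pi_1(\Theta)\to\pi_1(D_k)$ is onto, the natural map $\pi_1(D_k)\to\pi_1(Z^-)$ equals $\alpha\pi_w$.

Let $\beta:\Lambda*Q\to Q$ kill $\Lambda$. It defines a principal $Q$-covering of $K$. Over each $Z_s$ take the constant covering whose fibre is the set of sections over the cell $s$. Over $D_k$ take the covering defined by $\beta\pi_w$. Its pull-back to $\Theta$ is the restriction of the covering of $K$. Its pull-back to each $Z_s$ with $s\subseteq\Theta$ is constant, because $\beta\pi_w$ kills the groups $\Sigma_i$. So these coverings form a compatible system. They define $\nu:\pi_1(Z^-)\to Q$ with $\nu\alpha=\beta$, and thus $Q$ is a retract.

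Suppose that $w=1$ in $\widehat Q$. Then the normal closure of $w$ in $\Lambda*Q$ lies in every subgroup of finite index, hence in every subgroup of finite index of $\pi_1(K)$. This normal closure contains $\pi_w(\ker\pi)$. So $\alpha\pi_w(\ker\pi)$ dies in every finite quotient of $\pi_1(Z^-)$, and the completions coincide.

Conversely, suppose that $w$ survives in a finite quotient of $Q$. Choose a word $\tau$ in $\tau_1,\dots,\tau_m$ with $\pi(\tau)=g_0$. Then $\tau^{-1}\tau_0\in\ker\pi$ and $\nu\alpha\pi_w(\tau^{-1}\tau_0)=w$. So an element of the kernel of $\pi_1(Z^-)\to\pi_1(Z^+)$ survives in a finite quotient.
\end{proof}

\section{Quasiconvexity of the conjugate configuration}

Let $Y^\pm=(Z^\pm)^\sigma$ and $G=\pi_1(Y^+)$. The diagram $Y^+$ consists of the embedded subvarieties $Y_s=Y(U_s)$ and $Y_\omega=X_2(k)$ of $X_n(k)$. The inclusions induce a homomorphism $\rho:G\to\Gamma_n(k)$. This section is devoted to the following proposition.

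\begin{prop}\label{after}
The homomorphism $\rho$ is injective and its image is quasiconvex.
\end{prop}

The universal covering gives principal $G$-coverings $\widetilde Y_a\to Y_a$, inclusions $\widetilde Y_a\to\widetilde Y_b$ for $a\le b$, and compatible $\rho$-equivariant maps $\delta:\widetilde Y_a\to\B^n$. A \emph{piece of type $a$} is a component of $\widetilde Y_a$. Since $\pi_1(Y_a)$ injects into $\Gamma_n(k)$, the map $\delta$ takes each piece isometrically onto a lift of $Y_a$.

We write $T\le S$, and say that $T$ is below $S$, if one of the inclusions takes $T$ into $S$. A piece of type $a$ is below exactly one piece of each type $b\ge a$. It is above at least one piece of each type $b\le a$. When cells of $K$ have a common vertex, or are faces of one cell, we lift them to $\widetilde K$ accordingly and keep their names.

\begin{lem}\label{pieces}
\begin{itemize}
\item[(i)] Let $T,T'\le S$, where the types $t,t'$ of $T,T'$ are faces of one cell, and suppose $d(\delta T,\delta T')\le R_1$. Then $t\cap t'\neq\emptyset$, the pair $(\delta T,\delta T')$ is congruent to $(\B_t,\B_{t'})$, and some piece below $T$ and $T'$ has image $\delta T\cap\delta T'$.
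\item[(ii)] Let $S,S'$ be above a common piece, and let their types be cells $s,s'$ sharing an inner vertex. Then $(\delta S,\delta S')$ is congruent to $(\B_s,\B_{s'})$, and some piece below $S$ and $S'$ has image $\delta S\cap\delta S'$.
\item[(iii)] Let $T\le S$ and $T\le\Omega$, where $S,T,\Omega$ have types $s,s_\Theta,\omega$ and $\delta\Omega=\B(W)$. Then $\delta S=c\B_s$ for some $c\in\Lambda$, and $\delta T=\delta S\cap\B(W)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The ball $\delta S$ lies in a lift of a coordinate copy of $X_5(k)$. By choice (3), the faces meet and $(\delta T,\delta T')=(c\B_t,c\B_{t'})$, where $c\in\Phi_{v_x}$ for a common vertex $x$. The intersection $c\B_{t\cap t'}$ is a lift of $Y_{t\cap t'}$ inside $\delta S$, so it is the image of a piece $T''\le S$. The piece of type $t$ above $T''$ meets $T$, so it equals $T$. The same holds for $T'$.

(ii) Take a piece $P$ below $S$ and $S'$ whose type is a vertex $x$. Then $\delta P=cv_x$ with $c\in\Phi_{v_x}$. For every cell $t$ containing $x$, the only lift of $Y_t$ through this point is $c\B_t$. Apply this to $s$, $s'$ and $s\cap s'$, and use Lemma \ref{linear}(ii).

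(iii) Argue as in (ii) with $P\le T$. Now $\delta P$ is a lift in $\B(W)$ of a point of $X_2(k)$, so we may take $c\in\Lambda$. Then use Lemma \ref{linear}(i).
\end{proof}

A \emph{chain} from $(S,z)$ to $(S',z')$ consists of pieces $S=S_1,\dots,S_l=S'$ and points $z=z_0,\dots,z_l=z'$, such that consecutive pieces are comparable and $z_{j-1},z_j\in\delta S_j$. It defines a broken geodesic in $\B^n$, whose length is the \emph{length} of the chain. Since the universal covering is connected, any two pairs $(S,z)$ with $z\in\delta S$ are joined by a chain.

\begin{lem}\label{short}
Suppose there is a chain of length at most $R$ from $(S,z)$ to $(S',z')$. Then there is one of length at most $d(z,z')+6\kappa$. If the types of $S$ and $S'$ are inner vertices, then $S=S'$.
\end{lem}

\begin{proof}
\emph{Step 1. If a chain of length at most $R$ has no piece of type $\omega$, then some piece $T$ is below all its pieces and satisfies $d(z_l,\delta T)\le R+2\kappa$.}

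We construct pieces $T_j\le S_1,\dots,S_j$ such that $d(z_j,\delta T_j)$ is at most the length of the chain up to $z_j$, plus $\kappa$ for each strict inequality in $T_1\ge\dots\ge T_j$. There are at most two strict inequalities, since $K$ has dimension $2$.

Put $T_1=S_1$. If $T_j\le S_{j+1}$, put $T_{j+1}=T_j$. Otherwise $S_{j+1}\le S_j$. Since $z_j\in\delta S_{j+1}$, Lemma \ref{pieces}(i) applies to $T_j,S_{j+1}\le S_j$. It gives a piece $T_{j+1}<T_j$ below $S_{j+1}$ with image $\delta T_j\cap\delta S_{j+1}$. By choice (1), $d(z_j,\delta T_{j+1})\le d(z_j,\delta T_j)+\kappa$. This completes the induction.

\medskip
\emph{Step 2. One of the following holds.}
\begin{itemize}
\item[(A)] $S$ and $S'$ satisfy the hypotheses of Lemma \ref{pieces}(ii).
\item[(B)] There is a piece $\Omega$ of type $\omega$ such that each of $S,S'$ is above a piece that is below $\Omega$, and the types of $S,S'$ share no inner vertex.
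\end{itemize}
Here $\omega$ is regarded as having no inner vertices.

If the chain has no piece of type $\omega$, Step 1 gives a piece $T\le S,S'$. Either (A) holds, or the type of $T$ lies in $\Theta$ and (B) holds.

Otherwise apply Step 1 to each maximal subchain with no piece of type $\omega$. The resulting piece is below the pieces of type $\omega$ adjacent to the subchain. A piece is below at most one piece of type $\omega$, so all pieces of type $\omega$ in the chain are equal, say to $\Omega$. Thus (B) holds, unless the types of $S,S'$ are cells $s,s'$ sharing an inner vertex.

In that case Step 1, applied to the first and last subchains, gives pieces $T\le S,\Omega$ and $T'\le S',\Omega$ whose images are within $R+2\kappa$ of the broken geodesic. Hence $d(\delta T,\delta T')\le R_1$. Their types are faces of one cell by (K3). Lemma \ref{pieces}(i), applied in $\Omega$, gives a piece below both, so (A) holds.

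\medskip
\emph{Step 3.} In case (A), the segment $[z,z']$ passes within $\kappa$ of a point $y\in\delta S\cap\delta S'$. By Lemma \ref{pieces}(ii) there is a chain through $y$, and its length is at most $d(z,z')+2\kappa$.

In case (B), compose $\delta$ with an element of $\Gamma_n(k)$ so that $\delta\Omega=\B(W)$. If $S$ has type a cell $s$, there is a piece $T\le S,\Omega$ of type $s_\Theta$. Otherwise $S=\Omega$, and we put $T=\Omega$. Define $T'$ in the same way. By Lemma \ref{pieces}(iii),
$$\delta S\subseteq\B(W\oplus F),\qquad \delta S'\subseteq\B(W\oplus F'),$$
where $F,F'$ are spanned by the vectors $e_{j(x)}$ for the inner vertices $x$ of the two types. These vertices are distinct and lie over the collar, so they have distinct colours.

By choice (1), the segment $[z,z']$ passes within $\kappa$ of a point $y\in\B(W)$. Likewise $[z,y]$ passes within $\kappa$ of a point $y_1\in\delta T$, and $[y,z']$ within $\kappa$ of a point $y_2\in\delta T'$. The pieces $S,T,\Omega,T',S'$ and the points $z,y_1,y_1,y_2,y_2,z'$ form a chain of length at most $d(z,z')+6\kappa$.

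Finally, suppose that the types of $S$ and $S'$ are inner vertices. Then (B) is impossible, and (A) gives $S=S'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{after}]
Fix a piece $P$ whose type is an inner vertex, and let $z=\delta P$. For $g\in G$ choose a chain from $(P,z)$ to $(gP,\rho(g)z)$ whose length is within $1$ of the infimum. By Lemma \ref{short}, every subpath of length $\ell\le R$ with ends at distance $d$ satisfies $\ell\le d+6\kappa+1$. By choice (2), all subpaths satisfy $\ell\le\lambda d+\lambda$.

If $\rho(g)=1$, the chain has length at most $\lambda\le R$. Then $gP=P$ by Lemma \ref{short}. As $P$ is a point of a principal $G$-covering, $g=1$.

The spaces $Y_a$ are compact and finite in number, so the images of all pieces lie within a bounded distance of $\rho(G)z$. Any two points of this orbit are therefore joined by a uniform quasigeodesic that stays near the orbit. So the orbit is quasiconvex.
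\end{proof}

\section{Profinite isomorphism problem}

\begin{proof}[Proof of Theorem \ref{general}]
Take $\Gamma=\Gamma_n(k)$, $G=\pi_1(Y^+)$ and $H=\pi_1(Y^-)$, with base point in $D_k^\sigma$. By Proposition \ref{after} we may identify $G$ with a quasiconvex subgroup of $\Gamma$.

The diagram $Y^+$ is obtained from $Y^-$ by replacing $D_k^\sigma$ with $X_2(k)$. By van Kampen's theorem, $G$ is the push-out of $H\leftarrow B\to A$. The composite $B\to H\to G\le\Gamma$ is the inclusion, so both maps from $B$ are injective. Hence $G=H*_BA$. As $H\cap A=B$ has infinite index in $A$, this gives (i).

If a hyperbolic group splits as a finite graph of groups with quasiconvex edge groups, then the vertex groups are quasiconvex \cite[Proposition 1.2]{Bow}. So $H$ is quasiconvex in $G$, and hence in $\Gamma$.

Lemma \ref{conj} identifies $\widehat H\to\widehat G$ with $\widehat{\pi_1(Z^-)}\to\widehat{\pi_1(Z^+)}$. Thus (ii), (iii) and (iv) follow from Proposition \ref{before}.

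It remains to check that the construction is algorithmic. The coloured complex $K$ is computable from $(Q,w)$. It is the union of a fixed finite complex and $[\Lambda:A]$ copies of $M$. The subvariety $Y_s$ is determined by the colours of the vertices of $s$, together with $s$ itself if it lies in the fixed complex, and otherwise with the copy of $M$ containing it. Since $n$ and $k$ are fixed, there are only finitely many such labels.

So $Y^-$ and $Y^+$ are assembled, according to a computable pattern, from a fixed finite collection of spaces and maps over $X_n(k)$. Choose once and for all base points, connecting paths and finite presentations for this collection, and record the induced homomorphisms, including those to $\Gamma$. From these finite data van Kampen's theorem computes presentations of $H$ and $G$ and the matrices of their generators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
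Let $Q$ be as in Theorem \ref{slob}, and enumerate the words $w_1,w_2,\dots$ in its generators. Let $H_j<G_j$ be the pair that Theorem \ref{general} assigns to $(Q,w_j)$.

Finitely generated profinite groups are Hopfian \cite[Proposition 2.5.2]{RZ}. So $\widehat H_j\cong\widehat G_j$ if and only if the surjection $\widehat H_j\to\widehat G_j$ is injective, that is, if and only if $w_j=1$ in $\widehat Q$. The set of such $j$ is not recursive. Its complement is recursively enumerable, by a search through the finite quotients of $Q$. Hence the set itself is not recursively enumerable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Finitely generated groups have isomorphic completions if and only if they have the same finite quotients \cite[Section 3.2]{RZ}. Given a recursive bound, we could decide whether $\widehat H_j\cong\widehat G_j$ by testing finitely many finite groups. This contradicts Theorem \ref{main}.

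(ii) Apply Theorem \ref{general}(iv) with $Q$ finite.
\end{proof}

\begin{rem}
Both groups vary in Theorem \ref{main}. The argument does not decide whether membership in the genus of a single linear hyperbolic group can be undecidable among linear hyperbolic groups.
\end{rem}

\end{document}
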